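\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}
\title{Classical Knots are Invisible to the Rational\\ Finite Type Invariants of Virtual Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
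\maketitle

\begin{abstract}
Goussarov, Polyak and Viro defined finite type invariants of virtual knots and raised the question whether these invariants tell virtual knots apart. We show that in characteristic zero they do not. Every rational finite type invariant of closed virtual knots, of any order, is constant on classical knots. On classical links these invariants restrict to exactly the polynomials in the linking numbers. The proof resembles the comparison of infinitesimal and global syzygies by which Lee proved that the pure virtual braid group is quadratic. We find the infinitesimal syzygies over $\Z$, and lift them over $\Q$ by means of Etingof--Kazhdan quantization. In positive characteristic they do not all lift, and the Borromean rings become visible.
\paragraph{MSC subject class:} Primary: 57K12; Secondary: 57K16, 17B62, 16T05
\paragraph{Keywords:} Virtual knots; Finite type invariants; Arrow diagrams; Syzygies
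\end{abstract}

\tableofcontents

\section{Introduction}

Our objects are the virtual links with $q$ components. They are generated by Gauss diagrams, that is, by finite sets of signed arrows drawn on a union $X$ of $q$ numbered oriented circles. The relations are the Reidemeister moves. Write $G^{\pm}_{ij}$ for an arrow of sign $\pm$ running from a short interval $i$ of $X$ to a short interval $j$. Among the moves are
\begin{gather}
\text{an arrow with adjacent ends may be erased,} \label{R1}\\
G^+_{12}G^-_{12}=G^-_{12}G^+_{12}=G^-_{12}*G^+_{12}=1, \label{R2}\\
G^+_{12}G^+_{13}G^+_{23}=G^+_{23}G^+_{13}G^+_{12}, \label{R3}
\end{gather}
where $*$ means that the heads come in the opposite order to the tails. All links in this paper are closed.

The graded counterpart of virtual links is the space $\A(X)$. It is generated by diagrams of unsigned arrows $r_{ij}$, with the relations
\begin{gather}
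\text{an arrow with adjacent ends is zero,} \tag{FI}\\
T_{ijk}:=[r_{ij},r_{ik}]+[r_{ij},r_{jk}]+[r_{ik},r_{jk}]=0. \tag{6T}
\end{gather}
These are the leading terms of (\ref{R1}) and (\ref{R3}) when we put $G^+=1+r$.

Following \cite{GPV}, an invariant of virtual links has order $\leq n$ if it vanishes on all diagrams with $n+1$ `semi-virtual' arrows $G^{\pm}-1$. On classical links it is then a Vassiliev invariant. Goussarov, Polyak and Viro raised the question whether their invariants distinguish virtual knots. A positive answer would imply that Vassiliev invariants distinguish classical knots.

We will show that for rational invariants the answer is negative: \emph{every one of them is constant on classical knots}. In particular the trefoil cannot be told from the unknot in any order. For links, only the linking numbers survive (Theorem \ref{Main}).

The method resembles that of \cite{Lee}. There, the associated graded of a filtered algebra is identified by checking that each relation among the leading terms of the relators (an infinitesimal syzygy) is the leading term of a relation among the relators themselves (a global syzygy). We make a similar comparison for the map from classical to virtual links. Each chord diagram on a circle, of positive degree, turns out to be a combination of the relators (6T) and (FI). This alone only lowers the order of an invariant by one on classical knots. But if these syzygies lift, then each difference of classical knots can be traded for classical terms of ever higher order, and so it is invisible.

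The lifting is a real condition. The infinitesimal syzygies hold over $\Z$, and yet a suitable multiple of Milnor's triple linking number is a finite type invariant modulo $p$ which detects the Borromean rings (Proposition \ref{Borromean}).

Section 2 reviews earlier work. Section 3 fixes notation and states the criterion, and Section 4 contains the proofs omitted there. In Section 5 we find the infinitesimal syzygies and lift them. The lifts rest on the universal form of Etingof--Kazhdan quantization, which we quote as Theorem \ref{EK}. Section 6 lists what is left undecided.

\section{Background}

Nothing in this section is used in the proofs.

\subsection{Invariants of Closed Virtual Knots}

It was observed in \cite{GPV} that closed virtual knots have no nonconstant invariants of order $\leq 2$, and that their one new invariant of order 3 vanishes on classical knots. The supply then grows: by \cite{BHLR} there are $4$ new rational invariants in order 4 and $17$ in order 5. Chrisman \cite{Chrisman} showed that no nonconstant finite type invariant is preserved by the virtualization move. This excludes Kauffman's extension of the coefficients of the Jones polynomial, but not other extensions.

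For each fixed $n$, Ito and Sakurai \cite{IS} constructed infinitely many classical knots which agree with a given one up to order $n$. Their examples depend on $n$. We know of no earlier pair of virtual knots shown to agree in all orders.

The closest analogue of our theorem concerns welded knots, where arrow tails are made to commute. Closed welded knots have no nonconstant finite type invariants at all \cite{BD,MY}. For virtual knots there are many, and it is only the classical knots that collapse.

\subsection{Syzygies and Quantization}

Lee's criterion \cite{Lee} generalizes one of Hutchings \cite{Hutchings} and is related to a theorem of Positselski and Vishik \cite{PV}, whence its name, the PVH Criterion. For the pure virtual braid group, Lee lifts the syzygies by hand, using the Zamolodchikov tetrahedron. Our syzygies involve a whole link, and we lift them by a change of variables instead.

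The change of variables comes from the quantization of Lie bialgebras \cite{EK1,EK2,EK6}. The idea that this quantization should relate virtual knots to arrow diagrams is not ours: see Polyak \cite{Polyak}, Haviv \cite{Haviv}, and \cite{BHLR,BD}.

There is also a hint from Lie theory. For a simple Lie algebra with its standard $r$-matrix, the two arrows with adjacent ends differ by a multiple of the Weyl vector. The Freudenthal--de Vries formula says that the weight of the theta graph is proportional to the squared length of that vector. So one may expect (FI) to kill closed trivalent diagrams. Lemma \ref{Commute} is a combinatorial statement of this kind.

\section{Overview of the Lifting Criterion}

\subsection{Diagrams and Contexts}

We use three kinds of diagram: Gauss diagrams, \textbf{arrow diagrams} (no signs) and \textbf{chord diagrams} (no signs and no directions). They are drawn on $X$, or on numbered oriented intervals called \textbf{strands}. The degree is the number of arrows or chords. We allow infinite series, with finitely many terms in each degree.

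A \textbf{context} is a diagram $E$ together with disjoint numbered intervals, called \textbf{sites}, which contain no endpoints. If $y$ is a diagram with one strand for each site, then $E[y]$ is the result of inserting $y$ at the sites. A relation such as (\ref{R3}) or (6T) is imposed in every context.

For diagrams on the same strands, $xy$ means $y$ followed by $x$. To \textbf{stitch} two strands is to join the end of one to the start of the other. As a shorthand we write a diagram on two strands as $y=y'\ot y''$. Its two stitchings are then $y''y'$ and $y'y''$, and
\[
x*y=x'y'\ot y''x''.
\]

\subsection{The Two Filtrations}

Fix a field $k$. Let $\V$ be the vector space spanned by virtual links on $X$, and let $\V_d$ be spanned by the diagrams with $d$ semi-virtual arrows. The invariants of order $\leq n$ are the linear functionals on $\V/\V_{n+1}$.

Let $\K$ be spanned by classical links on $X$, and let $\K_d$ be spanned by singular links with $d$ double points. A double point stands for
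\[
G^+_{12}-G^-_{21}=(G^+_{12}-1)-(G^-_{21}-1),
\]
so the natural map $\iota:\K\to\V$ sends $\K_d$ into $\V_d$.

Let $\C_d$ be the vector space with basis the chord diagrams of degree $d$ on $X$. A singular link is determined modulo $\K_{d+1}$ by its chord diagram, so there is a surjection $\C_d\to\K_d/\K_{d+1}$. If $D\in \C_d$ maps to the class of $c\in\K_d$, we call $D$ a \textbf{symbol} of $c$.

\subsection{The Graded Approximation}

Let $\D$ denote the span of arrow diagrams with no relations. Put
\[
\B=\D/(\mathrm{6T}),\qquad \A=\D/(\mathrm{6T},\mathrm{FI}).
\]
We write $\B(X)$ when the diagrams lie on $X$, and $\B_m$ when they lie on $m$ strands, and similarly for $\D$ and $\A$. The leading term of a double point is
\[
t_{12}:=r_{12}+r_{21}.
\]
Replacing every chord by $t$ defines Polyak's \textbf{averaging map} $\av$ from chord diagrams to arrow diagrams \cite{Polyak}.

\subsection{The Lifting Criterion}

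An \textbf{infinitesimal syzygy} of degree $d$ is an element $D\in\C_d$ such that $\av(D)$ is a combination of the relators (6T) and (FI). We say that it \textbf{lifts} if for every $n$ there is $c\in\K_d$ with symbol $D$ and with $\iota(c)\in\V_{n+1}$. This says that, up to any given order, $c$ is a combination of Reidemeister relators. We call such an identity a \textbf{global syzygy}.

This is the condition of \cite{Lee}, with the classical links added to the list of relators. We only need it for the syzygies in which they take part.

\begin{theorem}[Lifting Criterion]\label{Criterion}
Suppose that every infinitesimal syzygy lifts. Then the restrictions to classical links of the invariants of order $\leq n$ form a vector space of dimension at most
\[
\sum_{d=0}^n \operatorname{rank}\big(\av:\C_d\to\A(X)\big).
\]
\end{theorem}

\subsection{How the Criterion Can Fail}

\begin{proposition}\label{Borromean}
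For every prime $p$, there is an $\F_p$-valued finite type invariant of $3$-component virtual links which distinguishes the Borromean rings from the unlink.
\end{proposition}

We will see in Remark \ref{RkFailure} that this forces some infinitesimal syzygy not to lift over $\F_p$.

\section{Postponed Proofs}

\subsection{Proof of Theorem \ref{Criterion}}

Let $M_d$ be the image of $\K_d$ in $\V/\V_{n+1}$. The space of restrictions is dual to $M_0$, and $M_{n+1}=0$. We have surjections
\[
\C_d\longrightarrow \K_d/\K_{d+1}\longrightarrow M_d/M_{d+1}.
\]
An infinitesimal syzygy is a symbol of some $c$ whose image in $M_d$ is zero, so the composition kills it. Hence $\dim M_d/M_{d+1}$ is at most the rank of $\av$ on $\C_d$. Now sum over $d$. \qed

\subsection{Proof of Proposition \ref{Borromean}}\label{SecBorromean}

For $i\neq j$, let $\ell_{ij}$ be the sum of the signs of the arrows from circle $i$ to circle $j$. This is an invariant of virtual links, equal to the linking number on classical links.

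We will use the following observation twice. Suppose an invariant is given, on the subdiagrams of any fixed Gauss diagram, by a polynomial of degree $\leq n$ in the variables which record the presence of each arrow. Then it has order $\leq n$, since $(n+1)$-fold differences of such a polynomial vanish.

Choose a base point on each circle. Let $\alpha,\beta,\gamma,\gamma'$ run over the arrows $1\to3$, $2\to3$, $2\to1$ and $1\to2$ respectively. Write $\eps$ for the sign of an arrow, and $h$ and $\tau$ for the positions of its head and tail. Put
\[
\mu=\sum_{h(\alpha)<h(\beta)}\eps_\alpha\eps_\beta
+\sum_{h(\gamma)<\tau(\alpha)}\eps_\gamma\eps_\alpha
-\sum_{h(\gamma')<\tau(\beta)}\eps_{\gamma'}\eps_\beta .
\]
This is the coefficient of $X_1X_2$ in the Magnus expansion of the third longitude. It is unchanged by moves performed away from the base points, and on classical links it gives Milnor's triple linking number (see \cite{KP}). When a base point passes an endpoint, the formula shows that $\mu$ changes by $0$ or by some $\pm\ell_{ij}$. Therefore
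\[
\mu\prod_{i\neq j}\big(1-\ell_{ij}^{\,p-1}\big)\pmod p
\]
does not depend on the base points, and is an invariant of order at most $2+6(p-1)$. It equals $\pm1$ on the Borromean rings and $0$ on the unlink. \qed

\section{The Invisibility of Classical Knots}

\subsection{Overview}

\begin{theorem}\label{Main}
The restrictions to classical links of the rational invariants of virtual links of order $\leq n$ are exactly the polynomials of degree $\leq n$ in the linking numbers.
\end{theorem}

Distinct classical knots remain distinct as virtual knots \cite[Theorem 1.B]{GPV}. Taking $q=1$, we obtain:

\begin{corollary}
Every finite type invariant of virtual knots with values in a torsion-free abelian group is constant on classical knots. In particular, these invariants do not distinguish virtual knots, and do not detect the unknot.
\end{corollary}

\begin{corollary}\label{CorFinite}
For each $n$ there is an integer $N\geq1$ with the following property. If $v$ is an invariant of virtual knots of order $\leq n$, with values in any abelian group, then $Nv$ is constant on classical knots, and $v$ takes only finitely many values on them.
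\end{corollary}

\begin{proof}
Over $\Z$, the group $\V/\V_{n+1}$ is generated by the finitely many diagrams with at most $n$ arrows. The subgroup generated by the differences of classical knots is killed by every homomorphism to $\Q$, so it is finite. Take $N$ to be its order.
\end{proof}

The proof of Theorem \ref{Main} has the following steps.
\begin{itemize}
\item Find the infinitesimal syzygies. They all follow from one identity on three sites (Subsection \ref{SecInf}).
\item Recall the universal $R$-matrix and state the properties we need (Subsection \ref{SecR}).
\item Use it to lift the syzygies, and apply the criterion (Subsection \ref{SecGlobal}).
\item Prove the two statements about the $R$-matrix that were deferred (Subsections \ref{SecDictionary} and \ref{SecKink}).
\end{itemize}

\subsection{Finding the Infinitesimal Syzygies}\label{SecInf}

The arguments of this subsection work over $\Z$. Adding pairs of 6T relators gives
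\begin{equation}\label{Invariance}
[r_{01}+r_{02},t_{12}]=T_{012}+T_{021},\qquad
[t_{12},r_{10}+r_{20}]=T_{120}+T_{210}.
\end{equation}

\begin{lemma}\label{Commute}
Let $E$ be a chord diagram on $X$ with three sites. For $y\in\D_3$, let $f(y)$ be the class of $\av(E)[y]$ in $\A(X)$. Then
\[
f([r_{21},r_{31}])=f([r_{12},r_{13}])=f([t_{12},t_{13}])=0.
\]
\end{lemma}

\begin{proof}
Start from $\av(E)[r_{23}]$, and add an arrow whose head is at site 1 and whose tail is free to move. For each other endpoint $z$, including the new head, take the diagram with the tail just after $z$ minus the diagram with the tail just before $z$. Because $X$ consists of circles, each gap between consecutive endpoints occurs once with each sign. So these differences add up to zero.

The two ends of an averaged chord contribute zero, by (\ref{Invariance}). The new head contributes two diagrams with an isolated arrow, which vanish by (FI). Only the two ends of $r_{23}$ remain, and we get
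\[
f([r_{21}+r_{31},r_{23}])=0.
\]
Since $T_{231}=[r_{23},r_{21}+r_{31}]+[r_{21},r_{31}]$, it follows that $f([r_{21},r_{31}])=0$.

Next fix the tail at site 1 and move the head. In the same way $f([r_{12}+r_{13},r_{23}])=0$, and $T_{123}$ gives $f([r_{12},r_{13}])=0$.

These two identities hold for every numbering of the sites. So $f$ kills the first and last commutators in each $T_{ijk}$, and hence also the middle one, $[r_{ij},r_{jk}]$. Every term in the expansion of $[t_{12},t_{13}]$ is, up to sign, of one of these three kinds.
\end{proof}

\begin{proposition}\label{Rank}
The rank of $\av:\C_d\to\A(X)$ is at most the number of monomials of degree $d$ in $\binom q2$ variables. In particular, for $q=1$ every chord diagram of positive degree is an infinitesimal syzygy.
\end{proposition}

\begin{proof}
By Lemma \ref{Commute}, exchanging two adjacent ends of different chords does not change the class of $\av(D)$. If some chord has both ends on one circle, such exchanges isolate it, and the class is zero. Otherwise the class depends only on the number of chords joining each pair of circles.
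\end{proof}

\begin{remark}
The moving arrow has a topological origin. Consider a diagram on the sphere with a single virtual crossing, and an arc which passes under both of its branches. The arc cannot be pushed across the virtual crossing. But it can be swept under all the rest of the diagram, and it then arrives on the other side. Lemma \ref{Commute} combines the leading terms of several such sweeps. The remainders of these sweeps are not classical, which is why they do not provide the lifts.
\end{remark}

\begin{remark}\label{RkFailure}
Suppose that all syzygies lifted over $\F_p$. The products $\prod_{i<j}\binom{\ell_{ij}}{n_{ij}}$ with $\sum n_{ij}\leq n$ have order $\leq n$, and are linearly independent over $\F_p$ on classical links. By Theorem \ref{Criterion} and Proposition \ref{Rank} they would span all the restrictions. This contradicts Proposition \ref{Borromean}.
\end{remark}

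\subsection{The Universal $R$-Matrix}\label{SecR}

From now on $k=\Q$. Consider the linear symmetric monoidal category freely generated by a Lie bialgebra $\fa$ and by Drinfeld--Yetter modules $V_1,V_2,\dots$. These are objects with an action and a coaction of $\fa$, subject to the compatibility which, in finite dimensions, defines a module over the Drinfeld double. Morphisms are combinations of directed graphs without directed cycles, whose vertices are brackets, cobrackets, actions and coactions. We grade them by the number of cobrackets and coactions, complete with respect to this grading, and adjoin symmetric powers of $\fa$.

Let $\U_m$ be the endomorphism algebra of $V_1\ot\dots\ot V_m$. Call an arrow diagram on $m$ strands \textbf{acyclic} if its strands and arrows form no directed cycle. Call it \textbf{ordered} if on every strand all tails precede all heads. An acyclic diagram defines an element of $\U_m$, with a coaction at each tail and an action at each head.

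We write $P$ for the flip of two tensor factors. We write $\Delta_0$ for the doubling of a strand, which sums over all ways of distributing its endpoints between two copies. We write $\epsilon$ for the deletion of a strand, which gives zero unless the strand carries no endpoints.

A Yetter--Drinfeld module over a Hopf algebra $H$ with antipode $S_H$ is a module with a coaction $\delta v=v_{-1}\ot v_0$ such that
\[
\delta(hv)=h_1v_{-1}S_H(h_3)\ot h_2v_0 .
\]
Such modules form a braided category, with braiding $c(v\ot w)=v_{-1}w\ot v_0$.

We use the following known results. Part (a) is in \cite{Enriquez} and \cite[\S5]{ATL2}. Part (b) is due to Etingof and Kazhdan \cite{EK1,EK2,EK6}; for the form stated here see \cite[\S\S3, 5]{Severa} and \cite{ATL1}. These sources use different left and right conventions, which are interchanged by passing to opposite structures. Rational associators exist by \cite{Drinfeld}.

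\begin{theorem}\label{EK}
\begin{enumerate}
\item[(a)] In each degree, the ordered diagrams form a basis of $\U_m$.
\item[(b)] Let $\Phi$ be a rational Drinfeld associator. Give Drinfeld--Yetter modules the associativity constraint $\Phi(t_{12},t_{23})$ and the braiding $Pe^{t_{12}/2}$. Then there are a Hopf algebra structure $H$ on the symmetric algebra of $\fa$, a Yetter--Drinfeld $H$-module structure on each Drinfeld--Yetter module, and an element $J\in\U_2$, all given by universal formulas, with the following properties. The element $J$ has constant term $1$, and $(\epsilon\ot\id)J=(\id\ot\epsilon)J=1$. The identity on underlying objects, with tensor structure $J$, is a braided monoidal functor to Yetter--Drinfeld $H$-modules. The braiding of the latter is $c=PR$, where
\[
R=J_{21}^{-1}e^{t_{12}/2}J=1+r_{12}+(\text{higher degree}).
\]
\end{enumerate}
\end{theorem}

Part (a) lets us transfer identities to arrow diagrams. The next lemma is close to Polyak's description of $\B$ by trivalent diagrams \cite{Polyak}. We prove it in Subsection \ref{SecDictionary}.

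\begin{lemma}\label{Dictionary}
Let $j:\U_m\to\B_m$ send each ordered diagram to its own class. Then $j$ sends every acyclic arrow diagram to its own class. It commutes with renumbering, doubling and deleting strands, and with any stitching of a graph which leaves that graph acyclic. In particular $j$ is an algebra homomorphism.
\end{lemma}

We now regard $J$ and $R$ as elements of $\B_2$ as well. Put $\Delta=J^{-1}\Delta_0(\cdot)J$. Since $PR$ is a braiding,
\begin{gather}
(\Delta\ot\id)R=R_{13}R_{23},\qquad(\id\ot\Delta)R=R_{13}R_{12},\label{Hexagon}\\
R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}.\label{QYBE}
\end{gather}

Let $J_m\in\B_m$ be the iterated tensor structure for the bracketing $((V_1V_2)V_3)\cdots$. Let $P_i$ be the transposition $(i,i+1)$, and put $\Phi_i=\Phi(t_{1i}+\dots+t_{i-1,i},\,t_{i,i+1})$. Since the functor is braided monoidal, we have in $\B_m\rtimes S_m$
\begin{equation}\label{Conjugate}
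P_iR_{i,i+1}=J_m^{-1}\rho(\sigma_i)J_m,\qquad
\rho(\sigma_i):=\Phi_i^{-1}P_i\,e^{t_{i,i+1}/2}\,\Phi_i .
\end{equation}
What matters is that $\rho(\sigma_i)$ involves only averaged chords.

Finally, we need to know what $R$ assigns to a kink. Let $\kappa$ be the arrow on one strand whose tail comes just before its head, and let $\bar\kappa$ be the arrow whose head comes just before its tail.

\begin{proposition}\label{Kink}
Let $\tR\in\B_2$ be the inverse of $R$ for the product $*$. There is an element $Q\in\B_1$ with constant term $1$ such that
\[
\tR''\tR'=e^{-\kappa},\qquad \tR'\tR''=Q^{-1}e^{-\bar\kappa}Q .
\]
\end{proposition}

The proof is in Subsection \ref{SecKink}.

\subsection{Global Syzygies and the Lifting Criterion}\label{SecGlobal}

Fix $n$. Let
\[
\theta:\D(X)\longrightarrow\V/\V_{n+1}
\]
replace each arrow by $G^+-1$. For a Gauss diagram $\Gamma$, let $e(\Gamma)$ be obtained by replacing each $G^{\pm}$ by $(1+r)^{\pm1}$. By (\ref{R2}), in any context $G^-$ agrees with $\sum_{s\leq n}(1-G^+)^s$ modulo $\V_{n+1}$. Hence $\theta(e(\Gamma))=\Gamma$, and the same holds for $\Gamma$ on strands, inserted in any context.

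Choose a representative $\dot R=1+r+\cdots\in\D_2$ of $R$. Let $\zeta$ be the substitution $r\mapsto\dot R-1$, applied to all arrows of a diagram or context. It is the identity plus a map which raises degree, so it is bijective. It also satisfies $\zeta(E[y])=\zeta(E)[\zeta(y)]$. Put
\[
Z=\zeta\circ e,\qquad \Psi=\theta\circ\zeta^{-1}.
\]
Thus $Z$ replaces $G^{\pm}$ by $\dot R^{\pm1}$, and
\begin{equation}\label{Section}
\Psi(Z(\Gamma))=\Gamma\quad\text{in }\V/\V_{n+1}.
\end{equation}

Call $y\in\D_m$ \textbf{negligible} if $\Psi(E[y])=0$ for every context $E$ on $X$. This property is preserved by infinite sums, by stitching, and by both products with arbitrary diagrams. If $\Gamma_1=\Gamma_2$ is one of the moves (\ref{R1})--(\ref{R3}), then $Z(\Gamma_1)-Z(\Gamma_2)$ is negligible. Indeed
\[
\Psi(E[Z(\Gamma_i)])=\theta\big(\zeta^{-1}(E)[e(\Gamma_i)]\big),
\]
and the right side is $\Gamma_i$ inserted in a fixed combination of Gauss diagram contexts.

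\begin{lemma}\label{Descends}
The map $\Psi$ vanishes on the relators (6T) and (FI), and so it is defined on $\A(X)$.
\end{lemma}

\begin{proof}
By (\ref{R3}), the element
\[
y=\dot R_{12}\dot R_{13}\dot R_{23}-\dot R_{23}\dot R_{13}\dot R_{12}
\]
is negligible. Its lowest term is $T_{123}$. By (\ref{QYBE}), each higher term is a combination of 6T relators in contexts with at least one arrow. So $\Psi(E[T_{123}])$ is a combination of values $\Psi(E'[T_{123}])$ in which $E'$ has more arrows than $E$. Since $\Psi$ vanishes in degrees above $n$, descending induction shows that $T_{123}$ is negligible. We may now compute in $\B$.

By (\ref{R2}), $1-R^{-1}*R$ is negligible. Hence so is
\[
\tR-R^{-1}=(1-R^{-1}*R)*\tR .
\]
By (\ref{R1}) for negative arrows, both stitchings of $R^{-1}-1$ are negligible. Therefore both stitchings of $\tR-1$ are negligible. By Proposition \ref{Kink}, so are $e^{-\kappa}-1$ and $e^{-\bar\kappa}-1$. Taking logarithms, $\kappa$ and $\bar\kappa$ are negligible.
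\end{proof}

\begin{lemma}\label{Classical}
For each chord diagram $D$ on $X$, there are a singular classical link $L_D$ with chord diagram $D$, and a series of chord diagrams $z_D=D+(\text{higher degree})$, such that
\[
\iota(L_D)=\Psi(\av z_D)\quad\text{in }\V/\V_{n+1}.
\]
\end{lemma}

\begin{proof}
For a diagram $x$ on $m$ strands and a permutation $\pi$, let $\cl(x\pi)$ be its closure, formed as for a braid. Sliding endpoints around the circles shows that $\cl(y\,x\pi)=\cl(x\pi\,y)$ for every diagram $y$ on $m$ strands.

Let $b$ be a word in the braid generators $\sigma_i^{\pm1}$. The value of $Z$ on the closed braid is the closure of the corresponding word in the elements $P_iR_{i,i+1}$. By (\ref{Conjugate}) it equals
\[
\cl\big(J_m^{-1}\rho(b)J_m\big)=\cl\rho(b)\quad\text{in }\B(X),
\]
where $\rho$ is extended multiplicatively. This is the average of a series of chord diagrams.

Now cut $X$ into $m$ arcs, each containing at most one endpoint of $D$. This writes $\av D=\cl(t_{i_1j_1}\cdots t_{i_dj_d}\,\pi)$ for a permutation $\pi$. Choose a braid word $\beta$ with permutation $\pi$, and let $A_{ij}$ be the standard pure braid generators. Each $A_{ij}$ is a conjugate of some $\sigma_s^2$. So $A_{ij}-1$ is a braid with one double point, between strands $i$ and $j$, and $\rho(A_{ij})=1+t_{ij}+\cdots$. Let $L_D$ be the closure of
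\[
(A_{i_1j_1}-1)\cdots(A_{i_dj_d}-1)\,\beta .
\]
Applying $\cl\rho$ to this expression gives $\av z_D$ for a series $z_D$ of the required form. The claim follows from (\ref{Section}) and Lemma \ref{Descends}.
\end{proof}

\begin{proposition}\label{Lifts}
Over $\Q$, every infinitesimal syzygy lifts.
\end{proposition}

\begin{proof}
Let $D\in\C_d$ be an infinitesimal syzygy. If $d>n$, any element of $\K_d$ with symbol $D$ will do. Otherwise, solving one degree at a time, write
\[
D\equiv\sum_{D'}c_{D'}\,z_{D'}\qquad\text{modulo degree}>n,
\]
where $D'$ runs over the chord diagrams of degrees $d$ to $n$. Then $c=\sum c_{D'}L_{D'}$ lies in $\K_d$ and has symbol $D$. By Lemmas \ref{Classical} and \ref{Descends},
\[
\iota(c)=\Psi(\av D)=0\quad\text{in }\V/\V_{n+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Proposition \ref{Lifts}, Theorem \ref{Criterion} applies. With Proposition \ref{Rank}, it bounds the dimension of the space of restrictions by the number of monomials of degree $\leq n$ in $\binom q2$ variables.

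The monomials of degree $\leq n$ in the $\ell_{ij}$, $i<j$, are invariants of order $\leq n$, by the observation in Subsection \ref{SecBorromean}. They are linearly independent on classical links, since the linking numbers can be prescribed arbitrarily. So they form a basis of the space of restrictions.
\end{proof}

\subsection{Proof of Lemma \ref{Dictionary}}\label{SecDictionary}

Define the \textbf{defect} of an acyclic arrow diagram to be the number of pairs (head, tail) for which a directed path leads from the head to the tail. The ordered diagrams are exactly those of defect $0$.

If the defect is positive, then on some strand the head of an arrow $\alpha$ is followed immediately by the tail of a different arrow $\gamma$. Put site 2 around these two endpoints, site 1 around the tail of $\alpha$, and site 3 around the head of $\gamma$. The diagram is then the term $r_{23}r_{12}$ of $T_{123}$. Each of the other five terms arises in one of three ways:
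\begin{itemize}
\item by exchanging the two endpoints at site 2;
\item by moving the tail of $\gamma$ back to site 1;
\item by moving the head of $\alpha$ forward to site 3.
\end{itemize}
None of these changes creates a cycle or a new pair, and each destroys the pair (head of $\alpha$, tail of $\gamma$). So the five terms are acyclic and have smaller defect.

This 6T relation also holds in $\U_m$. It is the compatibility of action and coaction at site 2, rewritten by the comodule axiom at site 1 and the module axiom at site 3. By induction on the defect, an acyclic diagram has the same expression in ordered diagrams in $\U_m$ as in $\B_m$. This proves the first claim.

A general graph is reduced to arrow diagrams as in the proof of Theorem \ref{EK}(a). The cocycle identity moves all cobrackets ahead of all brackets. The comodule and module axioms then replace them by commutators of tails and of heads. These steps are local, and they create no new directed paths between points of the strands. So if a graph stays acyclic after a stitching, the same steps apply before and after it, and all the resulting arrow diagrams stay acyclic. By the first claim, $j$ commutes with the stitching.

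Renumbering, doubling and deletion preserve the span of ordered diagrams, so $j$ commutes with them. \qed

\subsection{Proof of Proposition \ref{Kink}}\label{SecKink}

The element $\tR''\tR'$ is the one called $u$ by Drinfeld, and Steps 1 and 3 follow his calculations in \cite{Drinfeld2}. The point is that $u$ is acyclic, and that in $\U_1$ it is determined by its coproduct. A related formula for the antipode of $H$ is in \cite{Severa}.

\paragraph{Step 1: an equation for $u$.}
We have $R(v\ot w)=v_0\ot v_{-1}w$. Define $\widehat R\in\U_2$ by $\widehat R(v\ot w)=v_0\ot S_H(v_{-1})w$. In the graphs of both elements, no directed path leads from the second strand to the first. So the stitchings which form $R*\widehat R$ and $\widehat R''\widehat R'$ are acyclic. The first gives $v_0\ot S_H(v_{-2})v_{-1}w=v\ot w$. By Lemma \ref{Dictionary}, $j(\widehat R)=\tR$, and $\tR''\tR'=j(u)$, where $u\in\U_1$ is given by
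\[
u(v)=S_H(v_{-1})v_0 .
\]

The Yetter--Drinfeld condition gives $\delta(uw)=S_H^2(w_{-1})\ot u(w_0)$. Since $c$ is $H$-linear,
\begin{align*}
c\,u_{V\ot W}(v\ot w)&=S_H(w_{-1})S_H(v_{-2})\cdot(v_{-1}w_0\ot v_0)\\
&=S_H(w_{-1})\cdot(w_0\ot uv)=u(w_0)\ot S_H(w_{-1})\,uv .
\end{align*}
Applying $c$ once more gives $S_H^2(w_{-1})S_H(w_{-2})\,uv\ot u(w_0)=uv\ot uw$. Now $c^2=J^{-1}e^{t_{12}}J$ and $u_{V\ot W}=J^{-1}\Delta_0(u)J$. Therefore
\begin{equation}\label{Equation}
e^{t_{12}}\Delta_0(u)=J(u\ot u)J^{-1}\quad\text{in }\U_2 .
\end{equation}

\paragraph{Step 2: solving the equation.}
Write two arrows as $a\ot b$ and $a'\ot b'$, with the tails first. Then $\kappa=ba$, and (6T) reads
\[
[a,a']\ot b\ot b'+a\ot[b,a']\ot b'+a\ot a'\ot[b,b']=0 .
\]
Stitching the first site to the second, or the second to the third, gives respectively
\[
[\kappa,a]\ot b=aa'\ot[b,b'],\qquad a\ot[\kappa,b]=-aa'\ot[b,b'] .
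\]
These relations are acyclic when applied to the two ends of an arrow in an acyclic diagram. Moving $\kappa$ along each strand of such a diagram, we see that the two ends of every arrow contribute opposite terms. So $\kappa_1+\kappa_2$ is central in $\U_2$. Since $\Delta_0(\kappa)=\kappa_1+\kappa_2+t_{12}$, it follows that $e^{-\kappa}$ satisfies (\ref{Equation}).

Equation (\ref{Equation}) has only one solution with constant term $1$. Indeed, the lowest term $x$ of the difference of two solutions has positive degree and satisfies $\Delta_0(x)=x\ot1+1\ot x$. Expand $x$ in ordered diagrams. The terms of $\Delta_0(x)$ with all tails on the first strand and all heads on the second have the same coefficients as $x$. No such terms occur on the right. By Theorem \ref{EK}(a), $x=0$. Hence $u=e^{-\kappa}$, which is the first formula.

\paragraph{Step 3: the other kink.}
Let $S_0$ reverse a strand and multiply by $-1$ for each endpoint on it. At each site of a 6T relator, every one of the three commutators has either a single endpoint or a commutator of two. Hence $\Delta_0$, $\epsilon$ and $S_0$ are well defined on $\B$. Together with stitching they obey the axioms of a Hopf algebra, so we may calculate in the usual notation.

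Put $Q=S_0(J')J''$ and $S(x)=Q^{-1}S_0(x)Q$. Write $\Delta(x)=x_1\ot x_2$. Applying $y\mapsto S_0(y')y''$ to $J\Delta(x)=\Delta_0(x)J$ gives $S_0(x_1)Qx_2=\epsilon(x)Q$, that is,
\[
S(x_1)x_2=\epsilon(x).
\]
Applied to (\ref{Hexagon}), this identity gives $(S\ot\id)(R)\,R=1$ and $R*(\id\ot S)(R)=1$. So $(S\ot\id)R=R^{-1}$ and $(\id\ot S)R=\tR$.

The map $\id\ot S$ turns the ordinary product into $*$. It therefore sends $R^{-1}$ to the $*$-inverse of $\tR$, which is $R$. Thus $(S\ot S)R=R$, and so $(S\ot S)\tR=\tR$. Finally, since $S_0(\kappa)=\bar\kappa$,
\[
\tR'\tR''=S(\tR')S(\tR'')=S(\tR''\tR')=S(e^{-\kappa})=Q^{-1}e^{-\bar\kappa}Q .
\]
This is the second formula. \qed

\section{Final Remarks}

\subsection{Other Coefficients}

For links, Proposition \ref{Borromean} shows that Theorem \ref{Main} needs characteristic zero. For knots, we have not decided whether some finite type invariant with torsion values is nonconstant on classical knots. Corollary \ref{CorFinite} limits what it could see. Also, by Proposition \ref{Rank}, an invariant of order $n\geq1$ with any coefficients restricts to a Vassiliev invariant of order at most $n-1$. A nonconstant restriction would come from an infinitesimal syzygy which does not lift over $\Z$.

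\subsection{Long Knots}

We used the fact that the components are closed twice: in the telescoping sum of Lemma \ref{Commute}, and to cancel $J_m$ in Lemma \ref{Classical}. The theorem is false for long virtual knots, to which the Vassiliev invariant of order 2 extends \cite{GPV}. We make no claim about whether finite type invariants distinguish long virtual knots, or whether Vassiliev invariants distinguish classical knots. Theorem \ref{Main} does show that the latter question cannot be answered by means of rational finite type invariants of closed virtual knots.

\end{document}
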